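\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\aut{\operatorname{Aut}}
\def\alb{\operatorname{Alb}}
\def\pic{\operatorname{Pic}}
\def\hilb{\operatorname{Hilb}}
\def\mult{\operatorname{mult}}
\def\vol{\operatorname{vol}}
\def\lie{\operatorname{Lie}}
\def\id{\operatorname{id}}
\def\PP{\mathbb P}
\def\Gm{\mathbb G_m}
\def\OO{\mathcal O}
\def\eps{\varepsilon}
\newenvironment{claimproof}{\par\vspace{.1in}\noindent\emph{Proof of Claim:}}{\hfill$\maltese$\par\vspace{.1in}}

\title[Wild automorphisms in every characteristic]{Wild automorphisms of zero entropy\\ in every characteristic}
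\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that, over an algebraically closed field of any characteristic, a projective variety with a wild automorphism of zero entropy is an abelian variety.
This is the case of the conjecture of Reichstein, Rogalski, and Zhang on which their description of projectively simple rings depends.
The proof shows that a wild, possibly nonautonomous, dynamical system of zero entropy becomes compound isotrivial on a finite cover.
Its main ingredient is a way of producing invariant fibrations from small Seshadri constants that remains valid in positive characteristic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\noindent
An automorphism of a projective variety is {\em wild} if it preserves no nonempty proper closed subset.
Reichstein, Rogalski, and Zhang~\cite{rrz} conjectured that only abelian varieties have such automorphisms.
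They came to the question from ring theory.
Over any algebraically closed field, they showed that a projectively simple graded algebra satisfying some standard hypotheses is, in large degree, the twisted homogeneous coordinate ring of a wild automorphism.
By a theorem of Keeler~\cite{keeler}, the automorphisms that arise in this way have {\em zero entropy}: their eigenvalues on the N\'eron--Severi group are roots of unity.

While this reduction is insensitive to the characteristic, the work on the conjecture itself has been in characteristic zero.
There it was proved for surfaces in~\cite{rrz}, studied in Kodaira dimension zero by Kirson~\cite{kirson}, and proved for threefolds other than Calabi--Yau threefolds by Oguiso and Zhang~\cite{oz}.
Bell and Moosa~\cite{bm} proposed approaching it through {\em compound isotrivial} dynamics, namely towers of equivariant fibrations whose generic fibres trivialise over a difference field extension.
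They proved the conjecture for the subclass of compound {\em fundamental} isotrivial dynamics.
These arguments rest on the Beauville--Bogomolov decomposition and on subadditivity of the Kodaira dimension, and the Calabi--Yau case leads to abundance problems.
In positive characteristic such tools are not generally available, and we know of no earlier results on the conjecture there.

In this paper we settle the zero entropy case by a method that works in characteristic~$p$.
We prove:

\begin{theorem*}
Suppose $X$ is a projective variety over an algebraically closed field of arbitrary characteristic.
If $X$ has a wild automorphism of zero entropy then $X$ is an abelian variety.
\end{theorem*}

This is Theorem~\ref{main}(a) below, and the consequence for projectively simple rings is Corollary~\ref{rings}.
It is not the whole conjecture.
What remains is the assertion, isolated in~\cite{oz}, that wild automorphisms have zero entropy, and we do not prove that.

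We follow~\cite{bm} in working with {\em $\sigma$-varieties}, where the dynamics is twisted by an automorphism of the base field, as these arise as generic fibres.
The proof has two halves.
In Sections~\ref{sec:hom} and~\ref{sec:comp} we prove the conjecture for all compound isotrivial dynamics, in every characteristic.
The obstacle met in~\cite{bm} is that a flag variety can be wild as a $\sigma$-variety.
We get around it by moving all flag varieties to the bottom of the tower, where the dynamics is untwisted and has a fixed point.
In Sections~\ref{sec:jets}--\ref{sec:zero} we show that wildness and zero entropy force compound isotriviality, on a finite cover.
A by-product is a corrected nonautonomous form of the conjecture: in characteristic zero, a wild $\sigma$-variety of zero entropy is the product of an abelian variety and a flag variety.

In the second half one has an invariant nef divisor class and must produce an invariant fibration.
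Over the complex numbers, Hwang and Keum~\cite{hk} showed that a polarisation whose Seshadri constant is small relative to its volume gives rise to a fibration.
Their proof differentiates divisors in families, following Ein, K\"uchle, and Lazarsfeld~\cite{ekl}, and relies on generic smoothness.
We replace this step by an estimate for a Wronskian (Lemma~\ref{triangle}), which holds in any characteristic once the polarisation dominates the canonical class.
We then apply the result on a $\PP^1$-bundle over $X\times X$, and reach a contradiction from a determinant that vanishes too much along the diagonal.
The idea of using this bundle and such a determinant comes, as we recall it, from the recent manuscripts of OpenAI on abundance in characteristic zero~\cite{oai}; no result from there is used.
Proposition~\ref{simple} adapts the jet space argument that Pillay and Ziegler~\cite{pz}, following Campana and Fujiki, gave for the Zilber dichotomy.

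\bigskip
\section{Preliminaries on $\sigma$-varieties}

\noindent
Throughout, $K$ is an algebraically closed field of any characteristic and $\sigma$ is an automorphism of~$K$.
Varieties and subvarieties are irreducible and reduced.

\begin{definition}
A {\em $\sigma$-variety} is a projective variety $X$ over $K$ together with an automorphism $\Phi$ of the scheme $X$ that induces $\sigma$ on $K$.
It is {\em wild} if no nonempty proper closed subset is invariant under~$\Phi$.
\end{definition}

Giving $\Phi$ amounts to giving an isomorphism $X\to X^\sigma$, as in~\cite{bm}.
When $\sigma=\id$, the {\em autonomous} case, $\Phi$ is an ordinary automorphism.
We also write $\sigma$ for the induced automorphism of $K(X)$, and call a subfield containing $K$ {\em stable} if $\sigma$ maps it onto itself.
A {\em finite cover} of $X$ is its normalisation in a finite extension of $K(X)$ to which $\sigma$ has been extended.
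An object is {\em periodic} if it is invariant under some iterate $\Phi^n$.
Iterates of wild $\sigma$-varieties are wild, and we pass to them freely.
An {\em extension} of $K$ is an algebraically closed field $\Omega\supseteq K$ with an automorphism extending a positive power of $\sigma$.
The corresponding iterate of $\Phi$ then acts on $X_\Omega$.

\begin{lemma}
\label{basic}
Suppose $X$ is wild.
\begin{itemize}
\item[(a)] $X$ is smooth and its finite covers are wild.
\item[(b)] An equivariant dominant rational map $f$ from $X$ to a $\sigma$-variety $Y$ is a flat morphism, and $Y$ is wild.
If $f$ is generically finite, generically smooth, or birational, then it is finite, smooth, or an isomorphism, respectively.
If its generic fibre is geometrically irreducible then so are all its fibres.
\item[(c)] Every stable subfield $E\subseteq K(X)$ is the function field of such a $Y$.
\item[(d)] If $E$ is algebraically closed in $K(X)$, and $\sigma$ is extended to $\overline E$, then $F:=(X\times_Y\operatorname{Spec}\overline E)_{\operatorname{red}}$ is a wild $\sigma$-variety over $\overline E$.
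\item[(e)] The periodic elements of $\overline{K(X)}$ lie in $K$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) and (b), the locus where any of the stated local properties fails is invariant and not dense, hence empty.
A proper invariant closed subset of a finite cover, or of $Y$, would give one of $X$.

For (c), let $V$ be the closure of the image of $\operatorname{Spec}K(X)$ in $X_E$.
It defines an equivariant $E$-point $t$ of $\hilb(X)$, and the closure $Y$ of the image of $t$ is a $\sigma$-variety.
Write $V=(V_0)_E$ with $V_0$ over $K(t)$.
Both $V$ and $V_0$ have function field $K(X)$.
So $E$ is contained in the function field of $V_0$ and is linearly disjoint from it over $K(t)$.
Hence $E=K(t)=K(Y)$.

In (d), $F$ is irreducible, and the image in $X$ of a proper invariant closed subset of $F$ is invariant and not dense.
For (e), a nonconstant periodic element of $K(X)$ would have a periodic polar divisor.
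Now consider minimal polynomials.
\end{proof}

We call $F$ the {\em step} $K(X)/E$, or the {\em fibre} of $X\to Y$.
Its function field is the compositum of $\overline E$ and $K(X)$, and by (b) this difference field determines it.

Let $N^1(X)$ be the group of divisors modulo numerical equivalence.
It is unchanged by extension of $K$.
We say that $X$ is {\em bounded} if $\Phi^*$ has finite order on $N^1(X)$, and has {\em zero entropy} if some iterate acts unipotently.
If $H$ is ample then $cH\pm D$ is ample for any $D$ and large $c$.
So these conditions say that $(\Phi^n)^*H$ is bounded, respectively grows at most polynomially.
In particular, both pass to finite covers, equivariant images, and fibres.
We will use two further remarks.
A periodic big class forces boundedness, because a multiple of it exceeds $H$ by an effective class.
And if $X$ has zero entropy and positive dimension then it has a nonzero periodic nef class in $N^1(X)$: pass to a unipotent iterate, and take a multiple of the leading coefficient of the polynomial $n\mapsto(\Phi^n)^*H$.

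\bigskip
\section{Homogeneity}
\label{sec:hom}

\noindent
By a {\em flag variety} we mean a quotient $G/P$ of a semisimple group by a parabolic subgroup scheme, which need not be reduced.
Its Albanese variety is trivial.
Each of its automorphisms has an iterate that acts linearly in some projective embedding, and therefore has a periodic point.
By~\cite{sds}, a projective variety that is homogeneous under an algebraic group is a product $A\times R$ of an abelian variety and a flag variety.
Every semilinear automorphism of $A\times R$ respects both projections, as the first is the Albanese map and every morphism from $A$ to the affine group $\aut^0(R)_{\operatorname{red}}$ is constant.

For isotrivial $\sigma$-varieties in characteristic zero, homogeneity is proved in~\cite[Section~4]{bm} using binding groups.
Here is a direct argument.

\begin{proposition}
\label{hom}
A bounded wild $\sigma$-variety is homogeneous, and has a model over the field $K_0$ of periodic elements of $K$.
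\end{proposition}

\begin{proof}
Note that $K_0$ is the algebraic closure of the fixed field.
Iterating, we have an invariant ample class $H$.
We may assume that all line bundles in this class are very ample without higher cohomology.
The images of $X$ under their complete linear systems form a constructible $\sigma$-stable subset of $\hilb(\PP^N)(K)$.
Its closure is defined over the fixed field, so the subset contains a $K_0$-point.
This gives the model.

After iterating again, $X$ and $H$ are defined over the fixed field.
Then $\Phi=g\circ\sigma_0$, where $\sigma_0$ acts through the coefficients and $g$ belongs to the algebraic group $G$ of automorphisms preserving the class $H$.
There is a closed $G$-orbit defined over $K_0$.
It is periodic under $\sigma_0$, and hence under $\Phi$, since $\Phi^j\in G(K)\sigma_0^j$.
By wildness it is all of $X$.
\end{proof}

\begin{remark}
\label{iso}
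A wild $\sigma$-variety is bounded if and only if some iterate is isotrivial.
If it is isotrivial then, over an extension, its function field is generated by finitely many invariant functions, and the sum of their polar divisors is big and invariant.
Conversely, in the proof above we may iterate until $g\in G^0$.
Adjoining a generic point $h$ of $G^0$ with $\sigma_0h\sigma_0^{-1}=g^{-1}h$ then conjugates $\Phi$ to $\sigma_0$.
\end{remark}

In characteristic $p$, inseparable covers and quotients of abelian varieties need not be abelian.
Wildness excludes this.

\begin{lemma}
\label{finite}
Suppose $\sigma=\id$ or the characteristic is zero.
\begin{itemize}
\item[(a)] If an abelian variety $A$ is wild, then every automorphism of the variety $A$ that has finite order and commutes with $\Phi$ is a translation.
\item[(b)] If $X'\to X$ is a finite cover of a wild $\sigma$-variety, then $X'$ is an abelian variety if and only if $X$ is.
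\end{itemize}
\end{lemma}

\begin{proof}
(a) Call the automorphism $g$, and let $\Phi_0$ be the linear part of $\Phi$.
The map $x\mapsto g(x)-x$ intertwines $\Phi$ and $\Phi_0$.
So its image, a coset $b+B$ of an abelian subvariety, is wild for $\Phi_0$.
As $g$ acts on $A/B$ as translation by $b$, this coset contains a torsion point.
Torsion points are periodic for $\Phi_0$, so $B=0$.

(b) Suppose first that $X'$ is abelian and that the cover is purely inseparable and nontrivial, so that $\sigma=\id$.
The derivations of $K(X')$ over $K(X)$ form a nonzero subspace of $\lie(X')\otimes K(X')$.
This defines a rational map from $X'$ to a Grassmannian of $\lie(X')$, equivariant for the linear action of $d\Phi_0$.
Its image is wild, and has a fixed point because the action is linear, so it is a point.
The derivations are therefore spanned by a restricted subalgebra of $\lie(X')$.
Thus $K(X)K(X')^p$ is the function field of the quotient of $X'$ by a nontrivial finite subgroup scheme.
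By induction on the degree, $X$ is abelian.
If instead $X$ is abelian and the cover is purely inseparable, apply this to $K(X')\subseteq K(X)^{1/p^a}$ for large $a$.

It remains to treat separable covers, which are \'etale by Lemma~\ref{basic}(b).
If $X$ is abelian then so is $X'$, by the Serre--Lang theorem~\cite[\S18]{mumford}.
If $X'$ is abelian then so is the Galois closure of the cover, to which $\Phi$ lifts.
An iterate of $\Phi$ centralises the Galois group, which therefore acts by translations.
\end{proof}

\begin{lemma}
\label{abab}
Suppose $\sigma=\id$ or the characteristic is zero.
If $X$ is wild and maps equivariantly onto an abelian variety $Y$, with fibre a bounded abelian variety, then $X$ is an abelian variety.
\end{lemma}

\begin{proof}
Let $E=K(Y)$.
By Proposition~\ref{hom} and Lemma~\ref{basic}(e), the fibre is $B_{\overline E}$ for an abelian variety $B$ over $K$.
Let $E_1=E^{1/p^a}$ for large $a$, or $E_1=E$ in characteristic zero.
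Over $E_1$ the reduced generic fibre is a torsor under its Albanese variety $\mathcal A$.
Fix a prime $\ell\geq3$ other than the characteristic, and put $E':=E_1(\mathcal A[\ell])$.
This is a finite stable extension of $E$.
Homomorphisms of abelian varieties are defined over any field where their $\ell$-torsion is rational~\cite{silverberg}, so $\mathcal A_{E'}\cong B_{E'}$.
We obtain finite covers $X'\to X$ and $Y'\to Y$ such that the generic fibre of $X'\to Y'$ is a $B$-torsor.
By Lemma~\ref{finite}, $Y'$ is abelian.

The torsor has finite order, so it admits a finite map to $B_{E'}$.
Hence $X'$ has a generically finite map to $B\times Y'$, and its Albanese map is generically finite.
The image of the generic fibre in $\alb(X')$ is a translate of an abelian subvariety $B'$, and $X'\to\alb(X')/B'$ factors through $Y'$.
So $\dim\alb(X')\leq\dim B+\dim Y'=\dim X'$.
Thus $X'$ is a finite cover of $\alb(X')$, and we apply Lemma~\ref{finite} twice.
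\end{proof}

\bigskip
\section{Compound boundedness}
\label{sec:comp}

\begin{definition}
A wild $\sigma$-variety $X$ is {\em compound bounded} if, for some iterate, there is a chain of stable subfields
$$K=E_0\subseteq E_1\subseteq\cdots\subseteq E_r=K(X),$$
each algebraically closed in $K(X)$, all of whose steps $E_i/E_{i-1}$ are bounded.
\end{definition}

By Remark~\ref{iso}, this includes all wild dynamics that are compound isotrivial in the sense of~\cite{bm}.
The point of this section is that a flag variety can be absorbed into the step beneath it.

\begin{lemma}
\label{merge}
If $X$ is wild and maps equivariantly onto a bounded $Y$, with fibre $F$ a bounded flag variety, then $X$ is bounded.
\end{lemma}

\begin{proof}
A line bundle on $X$ that is numerically trivial on $F$ is torsion there.
Taking norms, it is torsion on the generic fibre of $f:X\to Y$, so a multiple is represented by a vertical divisor.
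As $f$ is flat with irreducible fibres, the class lies in $f^*N^1(Y)_{\mathbb Q}$.
Iterate so that $\Phi$ acts trivially on $N^1(Y)$ and $N^1(F)$, and let $H$ be ample on $X$.
Then $\Phi^*H\equiv H+f^*D$ for some $D$.
Hence $(\Phi^n)^*H\equiv H+nf^*D$ is ample for all $n\in\mathbb Z$, which forces $f^*D\equiv0$.
\end{proof}

\begin{theorem}
\label{compound}
Suppose $X$ is wild, and some iterate has a compound bounded finite cover.
\begin{itemize}
\item[(a)] If $\sigma=\id$ then $X$ is an abelian variety.
\item[(b)] In characteristic zero, $X$ is the product of an abelian variety and a flag variety.
\end{itemize}
\end{theorem}

\begin{proof}
We first split a bounded step $E'/E$ in two.
By Proposition~\ref{hom} it has the form $A\times R$.
The subfield $\overline E(R)$ of its function field is preserved by $\sigma$ and by $\aut(\overline E/E)$.
It is therefore algebraic over the stable field $E^\flat:=E'\cap\overline E(R)$, which is algebraically closed in $E'$.
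The step $E'/E^\flat$ is the fibre of $A\times R\to R$, a bounded abelian variety.
The step $E^\flat/E$ is a finite image of $R$.
It is bounded with trivial Albanese variety, and so is a flag variety.

Let $X'$ be the cover.
Among the chains of a fixed length witnessing its compound boundedness, choose one that maximises the sum of the transcendence degrees.
If a step $E_i/E_{i-1}$ with $i\geq2$ had a nontrivial flag factor, we could replace $E_{i-1}$ by the larger field $E^\flat$, because $E^\flat/E_{i-2}$ is bounded by Lemma~\ref{merge}.
So these steps are abelian.
Splitting the first step, we see that $X'$ is a tower of bounded abelian steps over a wild flag variety $R$.

If $\sigma=\id$ then $R$ has a periodic point, and hence is a point.
Lemmas~\ref{abab} and~\ref{finite} now give (a).

In characteristic zero, Lemma~\ref{abab} shows that the smooth morphism $X'\to R$ has abelian fibres.
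As $R$ is simply connected and the Leray spectral sequence degenerates, these map isogenously to $\alb(X')$.
So $X'\to\alb(X')\times R$ is finite, hence \'etale, and $X'$ has the form $A\times R$.
The same is then true of the Galois closure of the \'etale cover $X'\to X$, so we may assume that this cover is Galois, with group centralised by $\Phi$.
Each element of the group has finite order, and so has a fixed point on $R$.
By wildness it acts trivially on $R$, and by Lemma~\ref{finite}(a) it acts on $A$ as a translation.
This gives (b).
\end{proof}

\bigskip
\section{Jets and invariant subvarieties}
\label{sec:jets}

\noindent
In this section $X$ is a smooth $\sigma$-variety of dimension $n\geq1$, not necessarily wild.
Divisors have rational coefficients.
We write $B\leq B'$ if $B'-B$ is pseudoeffective, and $B<B'$ if it is big.
Fix an extension $\Omega$ of the difference field $K(X)$, of infinite transcendence degree.
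A point of $X(\Omega)$ is {\em generic} if it is so over $K$.
All generic points are conjugate under $\aut(\Omega/K)$, and the tautological one, $x_0$, is fixed by $\Phi$.

Let $B$ be a big divisor on $X$, and $x$ a generic point.
Define $\eps(B)$ to be the supremum of $m/k$ such that $kB$ is integral and generates $m$-jets at $x$.
Define the {\em width} $w(B)$ to be the supremum of $\mult_xD$ over effective divisors $D<B$ on $X_\Omega$.
Both are homogeneous and nondecreasing in $B$, and counting sections gives
$$0<\eps(B)^n\leq\vol(B)\leq w(B)^n.$$
Note that $\mult_xD\leq c\,w(B)$ whenever $D$ is effective and $D\leq cB$.

For a line bundle $N$, the bundle of $m$-jets of $N$ has rank $R=\binom{m+n}{n}$, and graded pieces $\operatorname{Sym}^j\Omega^1_X\otimes N$ for $0\leq j\leq m$.
The determinant of the $m$-jets of $R$ sections of $N$, their {\em Wronskian}, is thus a section of
\begin{equation}
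\label{wr}
R\Big(N+\frac{m}{n+1}K_X\Big).
\end{equation}
Locally its entries are Hasse derivatives.
So a section with multiplicity $\mu$ at a point contributes a column that vanishes there to order at least $\mu-m$.

For $\rho>0$, let $Z_\rho(x)\subseteq X_\Omega$ be the intersection of the supports of all effective $D<B$ with $\mult_xD>\rho$, the empty intersection being $X_\Omega$.
These closed sets increase with $\rho$, and their components are defined over $\overline{K(x)}$.
The next lemma is our substitute for differentiation in families.

\begin{lemma}
\label{triangle}
Suppose $\eps(B)>1$ and $K_X\leq\Lambda B$, where $\Lambda$ is a positive integer, and let $c:=2^{n+1}(\Lambda+3)$.
Suppose $\rho\geq1$ is an integer and $x,y$ are generic with $y\in Z_\rho(x)$.
Then every effective $D<B$ with $\mult_xD\geq c\rho$ satisfies
$$\mult_yD\geq\frac{\mult_xD}{2c\rho}.$$
In particular, $Z_\rho(y)\subseteq Z_{2c\rho^2}(x)$.
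\end{lemma}

\begin{proof}
Scaling $D$ down, we may assume that $\mult_xD=c\rho$.
Suppose, toward a contradiction, that $\mult_yD<\frac12$.
The big divisor $B-D$ is the sum of an ample divisor and an effective divisor defined over $K$.
So a multiple of it is linearly equivalent to an effective divisor missing $x$ and $y$.
For sufficiently divisible $k$ we thus have a section $s$ of $kB$ with multiplicity $kc\rho$ at $x$ and less than $k/2$ at $y$.
We may also assume that $kB$ generates $k$-jets at $y$.

Let $R=\binom{k+n}{n}$.
Among the $k$-jets of $2kB$ at $y$, the sections in $s\cdot H^0(kB)$ span the ideal generated by $s$, whose dimension is at least $\binom{k/2+n}{n}\geq2^{-n}R$.
We can therefore choose $R$ sections of $2kB$, at least $2^{-n}R$ of them divisible by $s$, whose Wronskian does not vanish at $y$.
Divide its divisor by $(\Lambda+3)kR$ to obtain $D'$.
By~(\ref{wr}) we have $D'<B$, while
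$$\mult_xD'\geq\frac{c\rho-1}{2^n(\Lambda+3)}>\rho.$$
As $D'$ misses $y$, this contradicts $y\in Z_\rho(x)$.
\end{proof}

\begin{proposition}
\label{hk}
For all positive integers $n$ and $\Lambda$ there is a constant $C\geq1$ with the following property.
Suppose $B$ is big and satisfies
$$K_X\leq B,\qquad\Phi^*B\leq\Lambda B,\qquad\eps(B)\leq\Lambda.$$
Then through each generic point $x$ there is a positive-dimensional subvariety $W(x)$ of $X_\Omega$ such that:
\begin{itemize}
\item[(i)] The assignment $x\mapsto W(x)$ commutes with $\aut(\Omega/K)$ and, where defined, with automorphisms of $X_\Omega$ that fix the class of $B$.
If $y$ is a generic point of $W(x)$ over $\overline{K(x)}$ then $W(y)=W(x)$.
\item[(ii)] $W(x_0)$ is invariant under $\Phi$.
\item[(iii)] Every effective $D<B$ with $\mult_xD>C\eps(B)$ has multiplicity at least $C^{-1}\mult_xD$ along $W(x)$.
In particular, if $W(x)=X_\Omega$ then $w(B)\leq C\eps(B)$.
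\end{itemize}
\end{proposition}

\begin{proof}
Rescale $B$ so that $1<\eps(B)<2$.
We then have $K_X\leq\Lambda B$, and Lemma~\ref{triangle} applies.
Let $e(\rho)$ be the dimension of $Z_\rho(x)$ at $x$, which does not depend on the generic point $x$.

We first check that $e(2)\geq1$.
Near $x$, the set $Z_2(x)$ is cut out by finitely many members of some $|kB|$, each with multiplicity greater than $2k$ at $x$.
We may assume that $|kB|$ maps $X$ birationally onto its image $X'$, and hence isomorphically near $x$.
In any characteristic, the Seshadri constant of an ample line bundle at a smooth point equals the asymptotic order to which its powers generate jets; see~\cite[Theorem~5.1.17]{laz} and~\cite{fm}.
So the Seshadri constant of $\OO_{X'}(1)$ at $x$ is less than $2k$.
That is, some curve $\Gamma$ through $x$ has $\deg\Gamma<2k\mult_x\Gamma$.
This curve lies on each of our divisors.

Let $\rho_0=2$ and $\rho_{j+1}=2c(\Lambda\rho_j)^2$.
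There is $j<n$ with $e(\rho_j)=e(\rho_{j+1})=:e$.
Put $\rho:=\Lambda\rho_j$.
Let $W$ be a component of $Z_{\rho_j}(x)$ of dimension $e$ through $x$.
It is also a component of $Z_\rho(x)$ and of $Z_{\rho_{j+1}}(x)$.
A generic point $y$ of $W$ over $\overline{K(x)}$ is generic in $X$, and lies on no other component of $Z_{\rho_{j+1}}(x)$.
By Lemma~\ref{triangle}, every component of $Z_\rho(y)$ through $y$ is contained in $W$.
Since $e(\rho)=e$, it follows that $W$ is the only such component.
By conjugation, $Z_\rho(x)$ has a unique component through $x$ for every generic $x$, and we call it $W(x)$.

This gives (i).
As $\Phi^*B\leq\Lambda B$, we have $\Phi(Z_{\rho_j}(x_0))\subseteq Z_\rho(x_0)$, and uniqueness gives (ii).
For (iii), apply Lemma~\ref{triangle} at a point of $W(x)$ that is generic over a field of definition of $W(x)$ and $D$.
We may take $C=2c\rho_n$.
\end{proof}

\bigskip
\section{Simplicity}

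\noindent
Suppose $X$ is wild, $\Omega$ is an extension, and $V\subseteq X_\Omega$ is a periodic subvariety.
Then $V$ dominates $X$, so that $K(X)\subseteq\Omega(V)$.
The field of definition of $V$ over $K$ is generated by its Hilbert point, and is stable for an iterate.

\begin{definition}
A wild $\sigma$-variety $X$ is {\em simple} if over no extension does it have a periodic subvariety $V$ with $0<\dim V<\dim X$.
It is {\em primitive} if it has no such $V$ whose field of definition is algebraic over $K(X)$.
\end{definition}

A nonconstant equivariant morphism from a primitive $\sigma$-variety is finite, as one sees by considering a component of its geometric generic fibre.

\begin{proposition}
\label{simple}
Suppose $X$ is wild, primitive, of zero entropy, and not bounded.
Then $\alb(X)$ is trivial and $X$ is simple.
\end{proposition}

\begin{proof}
Suppose the Albanese map $a:X\to A$ is nonconstant.
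The sum map $s:X^m\to A$ is surjective for large $m$.
For nef $N$ on $A$, the parallelogram law gives $0\leq s^*N\leq m\sum_i\operatorname{pr}_i^*a^*N$.
Hence $A$ has zero entropy, and so has a nonzero periodic nef class.
This class is pulled back from an ample class on a nonzero quotient $A'$ that it determines.
By primitivity $X\to A'$ is finite, so $X$ has a periodic ample class, a contradiction.
Thus $\alb(X)$ is trivial, and $\pic(X)$ is finitely generated and unchanged by extension.

Next, no nonzero effective divisor, over any extension, has a periodic class.
Otherwise a multiple would define a nonempty periodic linear system on $X$.
It is base point free by wildness, and defines a finite morphism by primitivity.
Again $X$ would be bounded.

Suppose now that $X$ is not simple.
Over all extensions, choose a proper periodic subvariety $V\subseteq X_\Omega$ of maximal dimension, and iterate to make it invariant.
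Enlarge $\Omega$ by adjoining independent generic points $x_1,x_2,\dots$ of $V$, each fixed by $\Phi$.
Let $m$ be least such that $V$ is defined over $\overline{K(x_1,\dots,x_m)}$.
Wildness excludes $m=0$ and primitivity excludes $m=1$.
Let $K':=\overline{K(x_1,\dots,x_{m-1})}$.
The locus of $x_m$ over $K'$ is invariant and properly contains $V$.
By maximality, $x_m$ is generic in $X$ over $K'$.

As $V$ is not defined over $K'$, there is $j$ such that the image of its ideal in $\OO_{X,x_1}/\mathfrak m^j$ is not defined over $K'$.
The Pl\"ucker point $u$ of this subspace lies in a projective space $P$ over $K'$ on which $\Phi$ acts semilinearly.
It is fixed by $\Phi$, algebraic over $K'(x_m)$, and not $K'$-rational.
So the locus $\Gamma\subseteq X_{K'}\times P$ of $(x_m,u)$ is invariant, generically finite over $X_{K'}$, and has nonconstant projection to $P$.
Pushing a general hyperplane section of $\Gamma$ forward to $X_{K'}$, we obtain a nonzero effective divisor with invariant class.
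This contradicts the previous paragraph.
\end{proof}

\bigskip
\section{Zero entropy}
\label{sec:zero}

\noindent
We now show that the situation of Proposition~\ref{simple} does not occur.

\begin{proposition}
\label{core}
A primitive wild $\sigma$-variety of zero entropy is bounded.
\end{proposition}

\begin{proof}
Suppose $X$ is a counterexample.
Then $d:=\dim X\geq2$, and $X$ is simple with trivial Albanese variety.
In particular $\pic(X\times X)=\pic(X)\times\pic(X)$.
After iterating, there is a nef line bundle $L\not\equiv0$ with $\Phi^*L\cong L$.

We indicate pullbacks from the two factors of $X\times X$ by subscripts.
Let
$$\pi:Z:=\PP\big(\OO\oplus\OO(L_2-L_1)\big)\to X\times X.$$
This is a smooth $\sigma$-variety of dimension $2d+1$, with two invariant sections $S$ and $S'$ whose complement $Z^\circ$ is a $\Gm$-torsor.
We label them so that $\pi_*\OO(S)=\OO\oplus\OO(L_2-L_1)$.
We take $\Omega$ as in Section~\ref{sec:jets}, for $Z$.

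Fix an ample $H$ and an integer $\lambda\geq1$ with $\Phi^*H\leq\lambda H$.
Put $\kappa:=6(d+1)$ and $\Lambda:=\max(2\lambda,\kappa)$, and let $C$ satisfy Proposition~\ref{hk} in dimensions $d$ and $2d+1$.
Choose $\eta>0$ small in terms of $d$ and $C$, and then an integer $t$ large in terms of $d$, $C$, and $\eta$.
The precise requirements will appear below.
Let
$$s_0:=\inf\{s>0:K_X+sH+tL\geq0\}.$$
For rational $s>s_0$, consider the big divisors
$$B=B(s):=K_X+2(sH+tL)\ \text{ on }X,\qquad M:=\pi^*(B_1+B_2)+tS\ \text{ on }Z.$$
We have $K_X\leq B$ and $sH+tL\leq B$, and hence $\Phi^*B\leq\Lambda B$.
It follows that $K_Z=\pi^*K_{X\times X}-S-S'\leq M$ and $\Phi^*M\leq\Lambda M$.
By simplicity and Proposition~\ref{hk},
\begin{equation}
\label{width}
w(B)\leq C\eps(B)\quad\text{ whenever }\eps(B)\leq\kappa.
\end{equation}
For $k$ such that $kB$ is integral, the decomposition into weight spaces for $\Gm$ is
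\begin{equation}
\label{weights}
H^0(Z,kM)=\bigoplus_{a=0}^{tk}H^0(X,kB-aL)\otimes H^0(X,kB+aL).
\end{equation}

\begin{claim}
\label{large}
If $\eta\leq\eps(B)\leq\kappa$ then $\eps(M)>\kappa$.
\end{claim}

\begin{claimproof}
Suppose not, and apply Proposition~\ref{hk} to $(Z,M)$.
Let $z$ be the tautological generic point, $W:=W(z)$, and $W_0:=\pi(W)$.
Both $W$ and $W_0$ are invariant.
We first show that $W$ is a union of fibres of $\pi$.
If not, then $W\to W_0$ is generically finite and $\dim W_0>0$.
Simplicity applies to the images and to the geometric generic fibres of the two projections of $W_0$, and leaves two cases.

In the first case a geometric generic fibre of one projection is all of $X_{\Omega'}$, for an extension $\Omega'$.
Above it, $W$ gives a periodic multisection of $\pi$ that is contained in neither $S$ nor $S'$.
Its intersections with $S$ and $S'$ are periodic divisors on $X_{\Omega'}$, and so are empty.
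Then $L$ becomes trivial on the multisection, contradicting $L\not\equiv0$.

In the second case $\dim W_0=d$ and both projections are onto.
Let $y$ be a generic point of $W$ over $\overline{K(z)}$.
An automorphism of $\Omega$ over $K(\pi(y))$ takes $y$ to $gy$ for some $g\in\Gm(\Omega)$.
By Proposition~\ref{hk}(i) it takes $W=W(y)$ to $gW$, and so preserves $W_0$.
The Hilbert point of $W_0$ is therefore purely inseparable over $K(\pi(y))\cong K(X\times X)$.
Let $Q$ be its locus over $K$, replaced by a Frobenius twist if necessary.
We obtain a nonconstant equivariant rational map $q:X\times X\dashrightarrow Q$ that is constant on $W_0$.
Its indeterminacy locus $I$ is invariant.
The components of $I\cap W_0$ are periodic of dimension less than $d$, so by simplicity $I\cap W_0$ is finite.
Let $D\neq0$ be a member, defined over $K$, of the linear system giving $q$.
It meets $W_0$ only inside $I$, and as $d\geq2$ it misses $W_0$ altogether.
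But $D$ is linearly equivalent to a sum of pullbacks of effective divisors from the two factors, onto both of which $W_0$ surjects.
So $D$ has positive degree on $W_0$, a contradiction.

Hence $W$ contains the fibre of $\pi$ through $z$.
Summing over $a$ in~(\ref{weights}), and using $B\pm aL\geq B/2$ for $0\leq a\leq t/2$, we get
$$\vol(M)\geq\int_0^t\vol(B-aL)\vol(B+aL)\,da\geq\frac t2\Big(\frac\eta2\Big)^{2d}.$$
We require $t$ to be so large that this exceeds $(4C^2\kappa)^{2d+1}$.
Then some nonzero section of some $kM$, over $\Omega$, has multiplicity at least $4C^2\kappa k$ at $z$.
By Proposition~\ref{hk}(iii), applied to its divisor divided by $2k$, it has multiplicity at least $4C\kappa k$ along the fibre through $z$.
So each of its components in~(\ref{weights}) has at least this multiplicity at $\pi(z)$.
On the other hand, using bases adapted to the order of vanishing in each factor, a nonzero component has multiplicity at most $kw(B)+2kw(B)$ there.
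By~(\ref{width}) this is at most $3C\kappa k$, a contradiction.
\end{claimproof}

Suppose $kM$ generates $m$-jets at the generic point, and let $R=\binom{m+2d+1}{2d+1}$.
We can choose $R$ weight vectors in~(\ref{weights}), defined over $K$, with nonzero Wronskian $\Theta$.
On $Z^\circ$ this is again a weight vector, of weight $Rb$ for some $0\leq b\leq tk$.
So its divisor on $Z^\circ$ is the pullback of an effective divisor $D_\Theta$ on $X\times X$.
By~(\ref{wr}), the classes of $D_\Theta$ on the two factors are
\begin{equation}
\label{classes}
R\Big(kB+\frac m{2d+2}K_X-bL\Big)\quad\text{ and }\quad R\Big(kB+\frac m{2d+2}K_X+bL\Big).
\end{equation}

\begin{claim}
\label{small}
There is a rational $s>s_0$ with $\eta\leq\eps(B(s))<3\eta$.
\end{claim}

\begin{claimproof}
The function $\eps(B(s))$ tends to infinity with $s$, and $B(2s)\leq3B(s)$.
So if the claim fails then $\eps(B(s))\geq\eta$ for all $s>s_0$.
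If $s_0=0$ then, by continuity of the volume, the invariant class $K_X+2tL$ is big, and $X$ is bounded.
Thus $s_0>0$, and we take $s_0<s<2s_0$.
By Claim~\ref{large}, either $\eps(B)>\kappa$ or $\eps(M)>\kappa$.
Using~(\ref{wr}) in the former case, and the first class in~(\ref{classes}) in the latter, we find that $K_X+\frac13B\geq0$.
That is, $K_X+\frac12(sH+tL)\geq0$.
Hence $K_X+\frac s2H+tL\geq0$, contradicting the definition of $s_0$.
\end{claimproof}

Fix such an $s$, and write $w:=w(B)$.
As $\eta$ is small, $w\leq3C\eta$ by~(\ref{width}), and Claim~\ref{large} applies.
So there are arbitrarily large $k$ for which $V:=H^0(Z,kM)$ generates $2k$-jets at the generic point.
Over the diagonal, $Z^\circ$ has a canonical section $\Delta\cong X$.
Let $x$ be a generic point of $X$ and $z^*\in\Delta$ the point above $(x,x)$.
We show that $V$ generates far fewer jets at $z^*$.
From now on $m=k$, so that $R=\binom{k+2d+1}{2d+1}$.

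\begin{claim}
\label{drop}
For large $k$, the sections with multiplicity greater than $2k$ at $z^*$ have codimension at most $R/2$ in $V_\Omega$.
\end{claim}

\begin{claimproof}
Let $\mathcal E$ be the pushforward of $\OO(kM)/\mathcal I_\Delta^{2k+1}\OO(kM)$ to $X$ under the first projection.
The conormal bundle of $\Delta$ has rank $d+1$ and determinant $K_X$.
So $\mathcal E$ is locally free of rank $r=\binom{2k+d+1}{d+1}$, and
$$\det\mathcal E=r\Big(2kB+\frac{2k}{d+2}K_X\Big)\leq4krB.$$

We check that $V$ generates $\mathcal E$ generically.
The slice of $Z^\circ$ over any generic point of the first factor is a copy of the $\Gm$-torsor $P$ of $L$.
On it $V$ restricts to one and the same space $V'$, namely the sum of the $H^0(kB+aL)$ over those $0\leq a\leq tk$ with $H^0(kB-aL)\neq0$.
Since $V$ generates $2k$-jets at the generic point of $Z$, so does $V'$ at the generic point of $P$.
Being stable under $\Gm$, it does so at every point of $P$ above $x$.
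And the fibre of $\mathcal E$ at $x$ is the space of $2k$-jets at one such point.

Let $U_j\subseteq V_\Omega$ consist of the elements whose image in $\mathcal E$ vanishes to order at least $j$ at $x$.
Let $r_j$ be the generic rank of the subsheaf of $\mathcal E_\Omega$ that they generate.
Complete $r_j$ generically independent elements of $U_j$ to a generic basis of $\mathcal E_\Omega$, using elements of $V$, and take the determinant.
This gives a nonzero section of $\det\mathcal E$ with multiplicity at least $jr_j$ at $x$.
Hence
$$jr_j\leq4krw.$$
Taking leading terms embeds $U_j/U_{j+1}$ in the space of $r$-tuples of forms of degree $j$ in $d$ variables.
Any $r_j+1$ of these tuples are dependent over the polynomial ring, so some projection to at most $r_j$ coordinates is injective on them.
As $d\geq2$, we obtain
$$\dim V_\Omega/U_{2k+1}\leq r+\sum_{j=1}^{2k}\frac{4krw}{j}\binom{j+d-1}{d-1}\leq r+c_d\,w\,k^{2d+1},$$
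where $c_d$ depends only on $d$.
We require $\eta$ to be so small that $3C\eta\,c_d<\frac1{4(2d+1)!}$.
Since $r=O(k^{d+1})$, the right-hand side is then at most $R/2$ for large $k$.
Finally, an element of $U_{2k+1}$ lies locally in $\mathfrak m_x^{2k+1}\OO_Z+\mathcal I_\Delta^{2k+1}$, and so has multiplicity greater than $2k$ at $z^*$.
\end{claimproof}

By Claim~\ref{drop}, after a linear change over $\Omega$, at least half of the sections defining $\Theta$ have multiplicity greater than $2k$ at $z^*$.
Their $k$-jets vanish there to order at least $k$.
So $D_\Theta$ has multiplicity at least $kR/2$ at $(x,x)$.
Being defined over $K$, it does not contain $\{x\}\times X$.
By~(\ref{classes}), its restriction to $\{x\}\times X$ is at most $3kRB$.
Therefore $w\geq\frac16$.
Our last requirement on $\eta$ is that $3C\eta<\frac16$, and we have a contradiction.
\end{proof}

\begin{theorem}
\label{main}
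Suppose $X$ is a wild $\sigma$-variety of zero entropy, in any characteristic.
Then some iterate has a compound bounded finite cover.
Consequently:
\begin{itemize}
\item[(a)] If $\sigma=\id$ then $X$ is an abelian variety.
\item[(b)] In characteristic zero, $X$ is the product of an abelian variety and a flag variety.
\end{itemize}
\end{theorem}

\begin{proof}
Consider chains $K=E_0\subsetneq\cdots\subsetneq E_r=K(X')$ of stable subfields, each algebraically closed in $K(X')$, where $X'$ is a finite cover of an iterate of $X$.
As $r\leq\dim X$, we can choose one of maximal length.
Every step is wild of zero entropy.
By Proposition~\ref{core} and Theorem~\ref{compound}, it suffices to show that every step is primitive.

Suppose the step $F$ given by $E_i/E_{i-1}$ is not, as witnessed by $V\subseteq F_\Omega$.
View $V$ as a subvariety of $(X_i)_\Omega$, where $X_i$ is the wild model of $E_i$, and let $u$ be its Hilbert point.
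Then $K(u)$ is finitely generated, stable for an iterate, and algebraic over $E_i$.
The transcendence degree of $E_i(u)$ over $E_{i-1}(u)$ is $\dim V$.
So that of $E_{i-1}(u)$ over $K$ lies strictly between those of $E_{i-1}$ and $E_i$.
Since $E_i$ is algebraically closed in $E_r$, the ring $E_r\otimes_{E_i}E_i(u)$ has a unique prime ideal, and the iterate acts on its residue field $E_r(u)$.
Taking relative algebraic closures in $E_r(u)$ of
$$E_0,\dots,E_{i-1},E_{i-1}(u),E_i(u),\dots,E_r(u)$$
gives a longer chain, a contradiction.
\end{proof}

The wild $\sigma$-variety structure on $\PP^1$ found in~\cite{bm} shows that the flag factor in (b) is needed.
We end with the application to rings.
Recall that an infinite-dimensional graded algebra is {\em projectively simple} if its nonzero graded ideals have finite codimension.

\begin{corollary}
\label{rings}
Let $A$ be a projectively simple connected graded algebra over an algebraically closed field of any characteristic.
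Suppose $A$ is strongly noetherian, is generated in degree one, and has a point module.
Then $A$ agrees in large degree with a twisted homogeneous coordinate ring $B(X,\mathcal L,\phi)$ where $X$ is a finite disjoint union of abelian varieties.
\end{corollary}

\begin{proof}
By~\cite[Theorem~2.5]{rrz}, which has no hypothesis on the characteristic, this holds for some smooth projective $X$, with $\phi$ wild and $\mathcal L$ a $\phi$-ample line bundle.
By~\cite[Theorem~1.2]{keeler}, the existence of such an $\mathcal L$ implies that an iterate of $\phi$ acts unipotently on $N^1(X)$.
So a further iterate restricts to a wild automorphism of zero entropy on each component of $X$.
Now apply Theorem~\ref{main}(a).
\end{proof}

\end{document}
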